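\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathfrak H}
\newcommand{\PP}{\mathcal P}
\newcommand{\DD}{\mathcal D}
\newcommand{\TT}{\mathcal T}
\newcommand{\mm}{\mathfrak m}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
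\numberwithin{equation}{section}

\renewenvironment{proof}[1][Proof]{\begin{trivlist}
\item[\hskip\labelsep{\bfseries #1:}]}{\qed\end{trivlist}}

\begin{document}

\title[Maass forms on $\GL(n)$ in polynomial time]{Completions of polynomials,
Eisenstein series, and the computation of Maass forms on $\GL(n)$ in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every fixed $n$, the Hecke--Maass cusp forms for $\SL_n(\Z)$
can be computed in deterministic polynomial time. The algorithm lists all
forms up to a given Laplace eigenvalue, with their spectral parameters and
Hecke eigenvalues to any number of digits, and it relies on no unproved
hypothesis. We show that a polynomial on the cone of positive matrices can be
completed to an automorphic function at a cost controlled by its failure of
automorphy. From this we deduce an approximate converse theorem which detects
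every cusp form.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
This paper concerns the problem of computing Maass cusp forms on $\GL(n)$
with a proof of correctness and a bound on the running time. We begin with the
classical case $n=2$, where the problem took its shape, and then turn to
higher rank.

Almost nothing is known about individual Maass cusp forms for $\SL_2(\Z)$
except through computation. The standard method, due to Hejhal \cite{He},
imposes automorphy on a truncated Fourier expansion and solves the resulting
linear system. It was introduced as a heuristic. Booker, Str\"ombergsson, and
Venkatesh \cite{BSV} showed that its output can be \emph{certified} in time
polynomial in the number of digits. They glue the translates of the truncated
expansion into an automorphic function which is almost an eigenfunction, and
then appeal to the spectral theorem. Child \cite{Ch} extended this to general
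level. A different rigorous method, suited to moderate precision, is based on
the trace formula \cite{BS, SH}.

We next describe the situation for $n\ge3$. Cusp forms exist in abundance, by
the Weyl laws of Miller \cite{Mi}, M\"uller \cite{Mu}, and Lindenstrauss and
Venkatesh \cite{LV}. The first numerical examples on $\GL(3)$ which are not
lifts were found by Bian and Booker \cite{Bi, Bo}. Many more, on $\GL(3)$ and
$\GL(4)$, were found by Farmer, Koutsoliotas, and Lemurell \cite{FKL}. These
computations solve equations that the coefficients of a cusp form must
satisfy. They prove neither that a cusp form lies near the solution nor that
no form was missed. In the direction of existence, Lee \cite{Le} obtained an
approximate converse theorem for $\GL(n)$, in which the continuous spectrum is
removed by the operator of \cite{LV}. That operator also annihilates some cusp
forms, for instance the symmetric square lifts when $n=3$. To our knowledge,
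no polynomial time method of finding the cusp forms was known for any $n\ge3$.

To state our results, fix $n\ge2$. Throughout, $C$ and $c$ denote positive
constants which depend only on $n$ and may change from line to line. Let
$\varphi_1,\varphi_2,\dots$ be an orthonormal basis of Hecke--Maass cusp forms
for $\SL_n(\Z)$, with Laplace eigenvalues $\lambda_1\le\lambda_2\le\cdots$ and
spectral parameters $\mu^{(j)}\in\C^n/S_n$. We write $T_{p,k}$, $1\le k<n$, for
the generators of the Hecke algebra at $p$. (The definitions are recalled in
Section \ref{forms}.) Our \textit{first} main result is

\begin{theorem}\label{main}
There is a deterministic algorithm which, given integers $T,X,D\ge2$, uses at
most $(TXD)^C$ bit operations and returns
\begin{enumerate}
\item[i)] a rational number $T'\in[T,T+1]$ and the exact number $m$ of indices
$j$ with $\lambda_j\le T'$;
\item[ii)] a list of $m$ entries, one for each of
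$\varphi_1,\dots,\varphi_m$, which gives the spectral parameter of that form and
its eigenvalues under all $T_{p,k}$ with $p\le X$, each with error at most
$2^{-D}$.
\end{enumerate}
\end{theorem}

Neither the Ramanujan conjecture nor simplicity of the spectrum is assumed.
The cutoff is moved from $T$ to $T'$ only to avoid deciding whether an
eigenvalue is exactly equal to $T$.

\begin{corollary}\label{numbers}
The spectral parameters of a fixed Hecke--Maass cusp form for $\SL_n(\Z)$, and
each of its Hecke eigenvalues, can be computed to $D$ digits in $O(D^C)$ bit
operations.
\end{corollary}

Instead of Fourier--Whittaker expansions we use ordinary \textit{polynomials}
in the entries of a positive definite matrix. The modular group, the Hecke
operators, and the invariant differential operators all act on these by
rational matrices. A non-constant polynomial is not an automorphic function in
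our sense. However, it can be ``completed'' to one by adding a correction
which is no larger, up to a polynomial factor, than its failure of automorphy
(Theorem \ref{completion}). This is a variant of the gluing in \cite{BSV}.

The completion leads to our \textit{second} main result, on which the
algorithm rests. For $\mu\in\C^n$ with $\sum\mu_i=0$ put
$\theta(\mu):=(e_2(\mu),\dots,e_n(\mu))$, where $e_k$ is the $k$th elementary
symmetric polynomial. The corresponding Laplace eigenvalue is
$\lambda(\mu):=\frac{n^3-n}{24}+e_2(\mu)$. Set
$\theta^{(j)}:=\theta(\mu^{(j)})$ and
\begin{align*}
\Sigma&:=\big\{\theta^{(j)};\ \lambda_j\le T+3\big\},\\
\Theta&:=\Big\{\theta(\mu);\ \textstyle\sum\mu_i=0,\
|\re\mu_i|\le\frac12-\frac1{n^2+1},\ \lambda(\mu)\in[0,T+2]\Big\}.
\end{align*}
The compact set $\Theta$ is known to contain all $\theta^{(j)}$ with
$\lambda_j\le T+2$.

\begin{theorem}\label{converseintro}
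Let $N$ be an integer exceeding a sufficiently large power of $T$. There is an
explicit family of Hermitian forms $Q_\theta$ on an inner product space of
dimension at most $N^C$, whose least eigenvalue $\sigma(\theta)^2$ satisfies
\[
N^{-C}\min\big(1,\dist(\theta,\Sigma)\big)\le\sigma(\theta)\le
N^C\big(\dist(\theta,\Sigma)+2^{-N}\big)\qquad(\theta\in\Theta).
\]
For $\theta\in\Q(i)^{n-1}$, the matrices of $Q_\theta$ and of the inner product
can be computed exactly, in time polynomial in $N$ and the length of $\theta$.
\end{theorem}

Locating a spectrum by means of a least singular value is familiar from the
method of particular solutions \cite{FHM, SU}. The obstacle here is that the
Laplace eigenvalues of cusp forms are embedded in the continuous spectrum. We
do not annihilate the Eisenstein series. We show that they cannot concentrate,
using Brumley's lower bound for Rankin--Selberg $L$-functions \cite{Br} in the
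manner of Lapid \cite{Lp}. For this reason no cusp form is lost.

Sections \ref{forms} and \ref{compl} treat polynomials and their completions.
Section \ref{eis} treats the non-cuspidal spectrum, and Theorem
\ref{converseintro} is proved in Section \ref{conv}. The last section contains
the algorithm. Our results concern complexity only: the exponents grow with
$n$, we have not evaluated the constants, and we do not claim that the method
is practical as it stands.

\section{Maass forms and polynomials associated to them}\label{forms}

Set $\G:=\SL_n(\Z)$ and $d:=n(n+1)/2$. Let $\PP\subset\R^d$ be the cone of
positive definite symmetric matrices, and let $\HH\subset\PP$ consist of those
of determinant one. For a function $f$ on $\PP$ and $g\in\GL_n(\R)$ we write
\[
f|g\,(Y):=f(gYg^t),\qquad Y^\natural:=(\det Y)^{-1/n}Y,\qquad
f^\natural(Y):=f(Y^\natural).
\]
We call $F$ \textit{automorphic} if $F^\natural=F$ and $F|\g=F$ for all
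$\g\in\G$. Such functions are identified with functions on $\G\backslash\HH$,
and $\|F\|$ denotes the norm in $L^2(\G\backslash\HH)$.

Write $Y=u\diag(y_1,\dots,y_n)u^t$ with $u$ upper unipotent. The functions
\[
I_\mu(Y):=\prod_{i=1}^n y_i^{\frac12\left(\mu_i+\frac{n+1}2-i\right)}
\]
are eigenfunctions of all $\GL_n(\R)$-invariant differential operators on
$\PP$. Let $\DD_k$, $1\le k\le n$, be the invariant operator of order $k$ with
eigenvalue $e_k(\mu)$. It is a polynomial over $\Q$ in the operators
$\tr((Y\partial_Y)^l)$ (see \cite{Ma}, \S6). Hence it has coefficients in
$\Q[Y]$ and does not raise the degree of a polynomial. The operator $\DD_1$ is
twice the Euler operator, and $\Delta:=\frac{n^3-n}{24}+\DD_2$ induces the
non-negative Laplacian on $\HH$.

For a prime $p$ and $1\le k<n$, let $a$ run through the representatives in
Hermite normal form of $\G\backslash\G\diag(p,\dots,p,1,\dots,1)\G$, where $p$
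occurs $k$ times. Their entries lie in $[0,p]$. Let $t_a$ be the power of $2$
with $1\le t_a(\det a)^{2/n}<2$, and set
\[
T_{p,k}f(Y):=\sum_a f(t_a\,aYa^t).
\]
On automorphic functions the factors $t_a$ have no effect, and this is the usual
unnormalized Hecke operator.

An automorphic function $F$ is \textit{cuspidal} if, for $1\le k<n$ and all
$Y$, the periodic function
\[
x\longmapsto F|u_k(x)\,(Y),\qquad
u_k(x):=\left(\begin{smallmatrix}1_k&x\\0&1_{n-k}\end{smallmatrix}\right),
\quad x\in\R^{k\times(n-k)},
\]
has mean zero. The cuspidal subspace of $L^2(\G\backslash\HH)$ has an
orthonormal basis $(\varphi_j)$ of eigenfunctions of all $T_{p,k}$ with
$\DD_k\varphi_j=e_k(\mu^{(j)})\varphi_j$ (see \cite{Go}). We shall use the
bounds of Donnelly \cite{Do} and of Luo, Rudnick, and Sarnak \cite{LRS}:
\begin{equation}\label{known}
\#\{j;\ \lambda_j\le T+3\}\le T^C,\qquad
\big|\re\mu^{(j)}_i\big|\le\tfrac12-\tfrac1{n^2+1}.
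\end{equation}
(For odd forms, the second bound is applied after twisting by an odd Dirichlet
character.)

For $Y\in\PP$ put
\[
\tau(Y):=\tr Y^\natural,\qquad
\mm(Y):=\min_{0\ne v\in\Z^n}v^tY^\natural v.
\]
The function $\mm$ is automorphic. Every point of $\HH$ is $\G$-equivalent to a
point of the Siegel set $\mathfrak S\subset\HH$ defined by
$|u_{ij}|\le\frac12$ for $i<j$ and $y_i\ge\frac34y_{i+1}$.

\begin{lemma}\label{reduction}
\begin{enumerate}
\item[i)] For $Y\in\mathfrak S$ and $\varrho:=\max_i y_i/y_{i+1}$, we have
$\tau(Y)\ll\mm(Y)^{1-n}$ and $\mm(Y)\gg\varrho^{-(n-1)/2}$.
\item[ii)] If $\g\in\G$ and $\tau(Y),\tau(\g Y\g^t)\le b$, then
$\sum\g_{ij}^2\le b^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $Y_{nn}=y_n$, and the least eigenvalue of $Y$ is $\gg y_n$. Thus
$\mm(Y)\asymp y_n$. Part i) now follows from $\prod y_i=1$ and
$y_n\ll y_i\le\varrho^{n-i}y_n$. In ii), the eigenvalues of $Y^\natural$ are at
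least $b^{1-n}$, so that $b\ge\tr(\g Y^\natural\g^t)\ge b^{1-n}\sum\g_{ij}^2$.
\end{proof}

\begin{lemma}\label{analytic}
Let $\varphi=\varphi_j$ and $\lambda=\lambda_j$.
\begin{enumerate}
\item[i)] For $g\in\SL_n(\R)$, the function $\varphi|g$ extends holomorphically
to the ball of radius $c$ about $1_n$ in $\C^d$, and there it is
$\ll e^{\sqrt\lambda}\tr(gg^t)^C$.
\item[ii)] For all $Y\in\PP$ we have
$\varphi(Y)\ll\exp\big(\sqrt\lambda-c\,\mm(Y)^{-1/(n-1)}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $e^{\sqrt\lambda\,t}\varphi|g\,(Y)$ on $\HH\times(-1,1)$ is
annihilated by $\Delta-\partial_t^2$. This operator is elliptic, has analytic
coefficients, and does not depend on $g$ or $\lambda$. By the interior analytic
estimates (\cite{Ho}, \S7.5), a solution extends to a fixed complex
neighborhood of $(1_n,0)$, where it is bounded by a constant times its
$L^2$-norm on a fixed real neighborhood. By Lemma \ref{reduction} ii), that
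norm is $\ll e^{\sqrt\lambda}\tr(gg^t)^C$. Composition with
$Y\mapsto Y^\natural$ gives i).

For ii) we may assume that $Y=gg^t\in\mathfrak S$ with $g$ upper triangular.
Choose $k$ with $y_k/y_{k+1}=\varrho$, and let $g_1,g_2$ be the corresponding
diagonal blocks of $g$. Then
\[
u_k(x_0+x)\,g=u_k(x_0)\,g\,u_k(g_1^{-1}xg_2),\qquad
|g_1^{-1}xg_2|\ll\varrho^{-1/2}|x|.
\]
Apply i) to $u_k(x_0)g$, with $x_0$ in the unit cube. It follows that the
periodic function $x\mapsto\varphi|u_k(x)\,(Y)$ extends holomorphically to
$|\im x|<c\sqrt\varrho$ and is $\ll e^{\sqrt\lambda}\varrho^C$ there. Its
Fourier coefficient at $\xi$ is therefore
$\ll e^{\sqrt\lambda}\varrho^Ce^{-c\sqrt\varrho|\xi|}$, and it vanishes for
$\xi=0$. We sum over $\xi$ and use Lemma \ref{reduction} i).
\end{proof}

We now fix the parameters for the rest of the paper. Let $N\ge(TXD)^{C_0}$ be an
integer, where $C_0=C_0(n)$ is sufficiently large. (For Theorem
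\ref{converseintro}, take $X=D=2$.) We write
\[
a\prec b\quad\text{or}\quad b\succ a\qquad\text{if}\qquad a\le N^Cb,
\]
where $C$ \textit{does not depend on} $C_0$. Put $H:=N^n$, $B:=H^n$, and
$(B_1,B_2,B_3,B_4):=(N,B,2B,4B)$. Define
\begin{align*}
K_i&:=\big\{Y\in\PP;\ \tau(Y)\le B_i,\ 4^{-i}\le(\det Y)^{1/n}\le4^i\big\}
\qquad(1\le i\le4),\\
K_0&:=\{Y\in K_3;\ \mm(Y)\le1/H\},\\
\G^*&:=\Big\{\g\in\G;\ \textstyle\sum\g_{ij}^2\le(2B)^n\Big\}.
\end{align*}
By Lemma \ref{reduction}, the set $\G^*$ contains every $\g$ which maps some
point of $K_3$ into $K_3$, and
\begin{equation}\label{thick}
\mm(Y)\ge1/H\quad\Longrightarrow\quad\tau(\g Y\g^t)<B\ \text{ for some }\g\in\G.
\end{equation}

For $0\le i\le3$, let $U_i$ be the union of those closed cubes of the grid
$B^{-2n}\Z^d$ which meet $K_i$, and let $|f|_i$ be the norm of $f$ in
$L^2(U_i)$ with respect to Lebesgue measure. The eigenvalues of a matrix in
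$K_3$ are $\gg B^{1-n}$. So on each of these cubes $\tau$, $\mm$, and
$\det^{1/n}$ vary by a factor of at most $1.1$. Consequently
$U_i\subset K_{i+1}$ for $1\le i\le3$, and $\mm\le2/H$ on $U_0$. Moreover, for
$p\le X$, the maps $Y\mapsto t_aaYa^t$ send $U_1$ into $K_2$.

\begin{lemma}\label{norms}
\begin{enumerate}
\item[i)] For $F\in L^2(\G\backslash\HH)$, we have
$|F|_1\le|F|_2\le|F|_3\prec\|F\|$.
\item[ii)] If $\lambda_j\le T+3$, then $|\varphi_j|\le2^{-N}$ on $U_0$.
\item[iii)] If $F$ lies in the span of these $\varphi_j$, then
$\|F\|\prec|F|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $K_4$, Lebesgue measure and the invariant measure agree up to factors
$\prec1$. Thus i) follows from Lemma \ref{reduction} ii). Part ii) follows from
Lemma \ref{analytic} ii), since $H^{1/(n-1)}=N^{n/(n-1)}$. Outside the image of
$K_1$ in $\G\backslash\HH$ we have $\mm\ll N^{-1/(n-1)}$ by Lemma
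\ref{reduction} i). There, \eqref{known} and Lemma \ref{analytic} ii) give
\[
|F|\le T^C\exp\big(\sqrt{T+3}-cN^{1/(n-1)^2}\big)\|F\|.
\]
The volume is finite and $C_0$ is large, so the image of $K_1$ carries at least
half of $\|F\|^2$. This proves iii).
\end{proof}

The next proposition shows that a single polynomial describes a cusp form on
the whole region of interest.

\begin{proposition}\label{approx}
There is an integer $M\prec1$ with the following property. For each $j$ with
$\lambda_j\le T+3$, there is a polynomial $f_j$ of degree at most $M$ such that
\[
|\partial^\alpha(f_j-\varphi_j)|\le2^{-N}\quad\text{on}\quad
K^*:=\bigcup_{\g\in\G^*}\g K_4\g^t\qquad(|\alpha|\le n).
\]
\end{proposition}

\begin{proof}
The matrices in $K^*$ and their inverses have entries $\prec1$ in absolute
value. By Lemma \ref{analytic} i) and Cauchy's inequalities, there is
$\eta=N^{-C}$ such that
\begin{equation}\label{deriv}
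|\partial^\alpha\varphi_j|\le e^NN^{C(|\alpha|+1)}\qquad(|\alpha|\le5N)
\end{equation}
on the $\eta$-neighborhood of $K^*$. Convolve the characteristic function of
the $\eta/2$-neighborhood with $5N$ bump functions of mass one and radius
$\eta/(20N)$. The resulting function $\psi$ equals $1$ near $K^*$ and is
supported in the $\eta$-neighborhood. Placing at most one derivative on each
bump, we see that $|\partial^\alpha\psi|\le N^{C|\alpha|}$ for $|\alpha|\le5N$.
Hence $\psi\varphi_j$ satisfies \eqref{deriv} on $\R^d$.

Choose $1\le A\prec1$ so that the support of $\psi$ lies in $[-A/2,A/2]^d$, and
put
\[
h(x):=(\psi\varphi_j)(A\cos x_1,\dots,A\cos x_d).
\]
The chain rule expresses $\partial_{x_i}^{5N}h$ as a sum of at most $(5N)^{5N}$
terms, each bounded by $e^NN^{CN}$. Therefore the Fourier coefficients of $h$
satisfy $|\widehat h(\xi)|\le e^N(M_0/|\xi|_\infty)^{5N}$ for some
$M_0\prec1$. Truncating the Fourier series at $|\xi|_\infty\le2M_0$ changes $h$
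and its derivatives of order at most $n$ by $\prec e^N2^{-5N}$. Since $h$ is
even in each variable, the truncation is a polynomial of degree at most $2dM_0$
in the $\cos x_i$. Finally, $\arccos$ has bounded derivatives of order at most
$n$ on $[-\frac12,\frac12]$.
\end{proof}

\section{Completions of polynomials}\label{compl}

Let $V$ be the space of complex polynomials on $\R^d$ of degree at most $M$,
with the inner product belonging to $|\cdot|_2$. Then $\dim V\prec1$. The
inequalities of Markov and Nikolskii, applied on each cube, give
\begin{equation}\label{markov}
\sup_{U_i}|\partial^\alpha f|\prec|f|_i\qquad(f\in V,\ |\alpha|\le n,\ 0\le i\le3).
\end{equation}

\begin{definition}
The \textit{defect} $\delta(f)\ge0$ of $f\in V$ is given by
\[
\delta(f)^2:=\sum_{\g\in\G^*}\big|f|\g-f\big|_3^2+|\DD_1f|_3^2+|f|_0^2.
\]
For $\theta=(\theta_2,\dots,\theta_n)\in\C^{n-1}$ we set
\[
Q_\theta(f):=\delta(f)^2+\sum_{k=2}^n|(\DD_k-\theta_k)f|_3^2,\qquad
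\sigma(\theta):=\min_{|f|_2=1}Q_\theta(f)^{1/2}.
\]
\end{definition}

The three terms of the defect measure the failure of invariance, of
homogeneity, and of decay in the cusp.

\begin{remark}\label{exact}
These forms can be computed exactly in polynomial time. There are $\prec1$
cubes to consider. Whether a cube meets $K_i$, $i\ge1$, is a semi-algebraic
condition of fixed format, from which the quantifiers can be eliminated once
and for all. For $K_0$ one tests such a condition for each of the $\prec1$
vectors $v\in\Z^n\setminus\{0\}$ with $|v|^2\le(2B)^{n-1}$. What remains is to
integrate polynomials over cubes with rational vertices.
\end{remark}

\begin{theorem}\label{completion}
To each $f\in V$ one can associate a smooth automorphic function $\widehat f$,
supported in the image of $K_3$ in $\G\backslash\HH$, such that
\[
\sup_{K_3}\big|\partial^\alpha(\widehat f-f)\big|\prec\delta(f)
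\qquad(|\alpha|\le n).
\]
\end{theorem}

\begin{proof}
Call a function \textit{small} at a point if its derivatives of order at most
$n$ at that point are $\prec\delta(f)$. We have
\[
f(Y)-f^\natural(Y)=\frac{\log\det Y}{2n}\int_0^1
(\DD_1f)\big((\det Y)^{-v/n}Y\big)\,dv.
\]
For $Y\in K_3$ the path of integration stays in $K_3$. By \eqref{markov},
$f-f^\natural$ is small on $K_3$.

Fix a smooth function $\chi_0:\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and
$0$ on $[2,\infty)$, and a smooth function $\omega:\R\to[\frac12,\infty)$ with
$\omega(s)=s$ for $s\ge1$. Set
\[
\chi:=\chi_0(\tau/B),\qquad S:=\sum_{\g\in\G}\chi|\g,\qquad
w_\g:=\frac{\chi|\g}{\omega(S)},\qquad
\widehat f:=\sum_{\g\in\G}w_\g\cdot f^\natural|\g.
\]
The sums are locally finite, and $\widehat f$ is automorphic with the stated
support.

Let $Y\in K_3$. Only those $\g$ with $\g Y\g^t\in K_3$ contribute to the
derivatives of $\widehat f$ at $Y$. They lie in $\G^*$, which has $\prec1$
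elements, and the derivatives of $w_\g$ of order at most $n$ are $\prec1$. If
$\mm(Y)>1/H$, then $S\ge1$ near $Y$ by \eqref{thick}. Hence $\sum w_\g=1$
near $Y$, and
\[
\widehat f-f^\natural=\sum_\g w_\g\cdot(f|\g-f)^\natural
\]
is small at $Y$ by \eqref{markov}. If $\mm(Y)\le1/H$, then $Y^\natural$ and all
contributing points $\g Y^\natural\g^t$ lie in $K_0$. In this case
$f^\natural$ and $\widehat f$ are both small at $Y$.
\end{proof}

We call $\widehat f$ the \textit{completion} of $f$. It is used only in the
proofs, and the algorithm never evaluates it.

\begin{corollary}\label{quasimode}
For $f\in V$ and $|\theta|\le N$, we have
\[
|\widehat f-f|_2\prec\delta(f),\qquad\|\widehat f\|\prec|f|_2+\delta(f),\qquad
\sum_{k=2}^n\|(\DD_k-\theta_k)\widehat f\|^2\prec Q_\theta(f).
\]
\end{corollary}

\begin{proof}
The first bound holds because $U_2\subset K_3$. By \eqref{thick}, each point of
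the support of $\widehat f$ is represented in $K_2$ or in $K_0$. This gives the
second bound. For the third, Theorem \ref{completion} and \eqref{markov} show
that $|(\DD_k-\theta_k)\widehat f|\prec Q_\theta(f)^{1/2}$ on $K_3$.
\end{proof}

\section{Eisenstein series}\label{eis}

In this section we show that a completion has little mass on any small piece
of the non-cuspidal spectrum near $\Theta$.

We first recall Langlands' spectral decomposition (\cite{La}; \cite{Ar}, \S7).
A \textit{datum} $\pi$ consists of a standard parabolic subgroup $P$ of type
$(n_1,\dots,n_r)$, a number $e\in\{0,1\}$, and representations $\pi_i$ in the
discrete spectrum of $\GL(n_i)$ over $\Q$. We require that the central
character of $\pi_i$ be trivial on $\R_{>0}$, that $\pi_i$ be unramified at all
primes, and that $\pi_{i,\infty}\otimes\mathrm{sgn}^e$ be spherical. Put
$\mathfrak a_P:=\{\xi\in\R^r;\ \sum n_i\xi_i=0\}$. For $\nu\in i\mathfrak a_P$,
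let $E(\pi,\nu)$ be the Eisenstein series formed from a unit vector $v_\pi$ of
level one and $\mathrm O(n)$-type $\det^e$. Its spectral parameter
$\mu(\pi,\nu)$ is the union of the parameters of the $\pi_i$, shifted by
$\nu_i$. We write $\theta(\pi,\nu):=\theta(\mu(\pi,\nu))$.

For $F\in C_c^\infty(\G\backslash\HH)$ we have
\begin{equation}\label{plancherel}
\|F\|^2=\sum_j|\langle F,\varphi_j\rangle|^2+
\sum_\pi\int_{i\mathfrak a_P}|\langle F,E(\pi,\nu)\rangle|^2\,d\nu.
\end{equation}
Here the Haar measure $d\nu$ depends only on $P$, and the sum omits the data
with $r=1$ and $\pi_1$ cuspidal. Replacing $F$ by $\DD_kF$ multiplies each
spectral coefficient by the corresponding value $e_k(\mu)$.

\begin{lemma}\label{residual}
There is a constant $C_1$ such that, if
$\dist(\theta(\pi,\nu),\Theta)\le2N^{-C_1}$ for a datum occurring in
\eqref{plancherel}, then $r\ge2$, all $\pi_i$ are cuspidal with Laplace
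eigenvalue at most $T+3$, and $|\nu|\ll\sqrt T$.
\end{lemma}

\begin{proof}
The parameters $\mu$ in the definition of $\Theta$ satisfy $|\mu|\ll\sqrt T$.
If the coefficients of a monic polynomial of degree $n$ are $\prec1$ and are
changed by at most $\varepsilon\le1$, its roots move by
$\prec\varepsilon^{1/n}$. So for large $C_1$ all coordinates of $\mu(\pi,\nu)$
have real part less than $\frac12$.

Suppose that $\pi_i$ is not cuspidal. By the theorem of M\oe glin and
Waldspurger \cite{MW}, its parameter consists of the numbers
$\mu'_k+\frac{b+1}2-l$, $1\le l\le b$, where $b\ge2$ and $\mu'$ is the
parameter of a cuspidal representation of $\GL(n_i/b)$. As $\sum\mu_k'=0$, one
of these numbers has real part at least $\frac12$, a contradiction. Thus all
$\pi_i$ are cuspidal, and so $r\ge2$. The other assertions follow from
\begin{equation}\label{lambda}
\lambda(\mu(\pi,\nu))=\frac{n^3-\sum n_i^3}{24}+\sum_i\lambda(\pi_i)
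+\frac12\sum_in_i|\nu_i|^2,
\end{equation}
where $\lambda(\pi_i)\ge0$ is the Laplace eigenvalue of $\pi_i$.
\end{proof}

Until the end of Proposition \ref{eisbound}, $\pi$ and $\nu$ satisfy the
conclusions of Lemma \ref{residual}. Let $\Lambda(s,\pi_i\times\widetilde\pi_j)$
be the completed Rankin--Selberg $L$-function, and put
\[
c_{ij}(s):=\frac{\Lambda(s,\pi_i\times\widetilde\pi_j)}
{\Lambda(1+s,\pi_i\times\widetilde\pi_j)},\qquad
\ell_{ij}(s):=s^{\kappa}L(1+s,\pi_i\times\widetilde\pi_j),
\]
where $\kappa=1$ if $\pi_i\simeq\pi_j$ and $\kappa=0$ otherwise. The arithmetic
input is Brumley's theorem (\cite{Br}, and his appendix to \cite{Lp}). It
states that $|L(1+it,\pi_i\times\widetilde\pi_j)|$, and the residue at $1$ when
there is a pole, are bounded below by a fixed negative power of $2+|t|$ times
the analytic conductors. Together with the convexity bound, which covers the
immediate vicinity of the pole, it gives
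\begin{equation}\label{brumley}
|\ell_{ij}(it)|\succ1\qquad(t\in\R,\ |t|\le N).
\end{equation}

\begin{lemma}\label{scalar}
In a region $|\re s|\le N^{-C}$, $|\im s|\le N$, the function $c_{ij}$ is
holomorphic and $|c_{ij}(s)|\prec1$.
\end{lemma}

\begin{proof}
For $|\re s|\le\frac12$ and $|\im s|\le N+1$, the function $\ell_{ij}$ is
holomorphic, and $|\ell_{ij}|\prec1$ by the convexity bound. By Cauchy's
inequality, the lower bound \eqref{brumley} persists for $|\re s|\le N^{-C}$.
The functional equation has conductor one. It shows that, up to a constant of
modulus one,
\[
c_{ij}(s)=\frac{\ell_{ji}(-s)}{\ell_{ij}(s)}
\prod_a\frac{\G_\R(1-s+\overline a)}{\G_\R(1+s+a)},\qquad
\G_\R(s):=\pi^{-s/2}\G(s/2).
\]
Here $a$ runs over the differences of the spectral parameters of $\pi_i$ and
$\pi_j$. By \eqref{known}, applied to $\GL(n_i)$ and $\GL(n_j)$, we have
$|\re a|\le1-\frac2{n^2+1}$. So in each quotient the two arguments have real
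parts in a fixed compact subset of $(0,\infty)$, and their imaginary parts are
opposite. By Stirling's formula the quotient is $\prec1$.
\end{proof}

The next bound is a special case of the majorizations of Eisenstein series in
\cite{Lp}. We include the short proof.

\begin{proposition}\label{eisbound}
If $F\in L^2(\G\backslash\HH)$ is supported in the image of $K_3$, then
$|\langle F,E(\pi,\nu)\rangle|\prec\|F\|$.
\end{proposition}

\begin{proof}
Let $\Lambda^{\mathbf T}$ be Arthur's truncation operator (\cite{Ar}, \S13). For
$Y\in K_3\cap\HH$ and $\g\in\G$, each principal minor of $\g Y\g^t$ is at least
$(2B)^{-n(n-1)}$. Hence there is a sufficiently regular $\mathbf T$ with
$|\mathbf T|\ll\log N$ for which the proper parabolic subgroups contribute
nothing to $\Lambda^{\mathbf T}$ on the image of $K_3$. It is therefore enough
to show that $\|\Lambda^{\mathbf T}E(\pi,\nu)\|\prec1$.

Fix $\xi\in\mathfrak a_P$ with distinct coordinates. For real $t$ put
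$\nu_t:=\nu+it\xi$ and
\[
\Omega(t):=\big\langle\Lambda^{\mathbf T}E(\pi,\nu),
\Lambda^{\mathbf T}E(\pi,\nu_t)\big\rangle.
\]
This function is continuous. Since the datum is cuspidal, Langlands' inner
product formula (\cite{Ar}, \S15) is exact:
\begin{equation}\label{MS}
\Omega(t)=\sum_{P'}\sum_{w,w'}v_{P'}\,
\frac{e^{\langle w\nu-w'\nu_t,\mathbf T\rangle}\,
\big\langle\mathcal M(w,\nu)v_\pi,\mathcal M(w',\nu_t)v_\pi\big\rangle}
{\prod_{\alpha}\langle w\nu-w'\nu_t,\alpha^\vee\rangle}
\end{equation}
whenever no denominator vanishes. Here $w$ and $w'$ run over the permutations
of the blocks which carry $P$ to the standard parabolic subgroup $P'$, the
$\alpha$ are the simple roots of $P'$, and the $v_{P'}$ are constants. By the
Gindikin--Karpelevich formula (see \cite{Sh}), the intertwining operator
$\mathcal M(w,\nu)$ sends $v_\pi$ to a unit vector independent of $\nu$,
multiplied by $\prod c_{ij}(\nu_i-\nu_j)$. The product is over the pairs $i<j$
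inverted by $w$.

By Lemma \ref{scalar}, the numerators in \eqref{MS} extend holomorphically in
$t$ to a disc $|t|<\eta=N^{-C}$, and they are $\prec1$ there. Each factor in a
denominator has the form $i(a+bt)$, where $a$ and $b$ are real and $|b|\gg1$ by
the choice of $\xi$. Thus the right hand side is meromorphic in the disc, with
$O(1)$ possible poles, all of them real. They are removable because $\Omega$ is
continuous on $\R$. There is a circle about $0$, of radius between $\eta/4$ and
$\eta/2$, which has distance $\gg\eta$ from the zeros of all denominators. On
it $|\Omega|\prec1$, and the maximum principle gives $\Omega(0)\prec1$.
\end{proof}

\begin{corollary}\label{mass}
Let $F$ be as in Proposition \ref{eisbound}, let
$\dist(\theta,\Theta)\le N^{-C_1}$, and let $0<\eta\le N^{-C_1}$. Then
\[
\sum_\pi\int_{|\theta(\pi,\nu)-\theta|\le\eta}
|\langle F,E(\pi,\nu)\rangle|^2\,d\nu\prec\eta^{1/2}\|F\|^2.
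\]
\end{corollary}

\begin{proof}
By Lemma \ref{residual} and \eqref{known}, there are $\prec1$ contributing data,
and for each of them $\dim\mathfrak a_P\ge1$. By \eqref{lambda}, the positive
definite form $\sum n_i|\nu_i|^2$ is confined to an interval of length $4\eta$,
and $|\nu|\ll\sqrt T$. The set of such $\nu$ has measure $\prec\eta^{1/2}$. Now
apply Proposition \ref{eisbound}.
\end{proof}

\section{An approximate converse theorem}\label{conv}

We can now show that a polynomial on which $Q_\theta$ is small is close to a
cusp form.

\begin{theorem}\label{converse}
Let $\dist(\theta,\Theta)\le N^{-C_1}$, $0<\eta\le N^{-C_1}$, and
$0<\varepsilon\le1$. Suppose that $f\in V$ satisfies $|f|_2\le1$ and
$Q_\theta(f)\le\varepsilon^2$. Then there is a function $F$ in the span of the
$\varphi_j$ with $|\theta^{(j)}-\theta|\le\eta$ such that $\|F\|\prec1$ and
\[
|f-F|_2\prec\frac\varepsilon\eta+\eta^{1/4}.
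\]
\end{theorem}

\begin{proof}
Let $F$ be the orthogonal projection of $\widehat f$ onto this span. By
Corollary \ref{quasimode}, $\|F\|\le\|\widehat f\|\prec1$. Apply
\eqref{plancherel} to $\widehat f$. The parameters at distance greater than
$\eta$ from $\theta$, whether cuspidal or not, contribute at most
\[
\eta^{-2}\sum_{k=2}^n\|(\DD_k-\theta_k)\widehat f\|^2\prec\varepsilon^2/\eta^2.
\]
The remaining non-cuspidal parameters contribute $\prec\eta^{1/2}$ by Corollary
\ref{mass}. The remaining cuspidal ones contribute $\|F\|^2$. Hence
$\|\widehat f-F\|\prec\varepsilon/\eta+\eta^{1/4}$. We conclude by Lemma
\ref{norms} i) and the bound $|f-\widehat f|_2\prec\varepsilon$.
\end{proof}

\begin{remark}
No condition on constant terms occurs in $Q_\theta$. Cuspidality is forced by
the smallness of $f$ on $U_0$ and by the position of $\theta$.
\end{remark}

In the other direction, let $\lambda_j\le T+3$. By Proposition \ref{approx} and
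Lemma \ref{norms},
\begin{equation}\label{upper}
Q_\theta(f_j)^{1/2}\prec|\theta-\theta^{(j)}|+2^{-N}.
\end{equation}
For the same reasons, every linear combination of these $f_j$ satisfies
\begin{equation}\label{riesz}
\sum|a_j|^2\prec\Big|\sum a_jf_j\Big|_1^2\le\Big|\sum a_jf_j\Big|_2^2
\prec\sum|a_j|^2.
\end{equation}
In view of Remark \ref{exact}, the next result contains Theorem
\ref{converseintro}.

\begin{theorem}\label{twosided}
If $\dist(\theta,\Theta)\le N^{-C_1}$, then
\[
\min\big(1,\dist(\theta,\Sigma)\big)\prec\sigma(\theta)\prec
\dist(\theta,\Sigma)+2^{-N}.
\]
\end{theorem}

\begin{proof}
The upper bound follows from \eqref{upper} and \eqref{riesz}. Let $A=N^C$ be
the factor implicit in the last bound of Theorem \ref{converse}, and put
$\eta_0:=\min(N^{-C_1},(3A)^{-4})$. If $\sigma(\theta)\ge\eta_0/(3A)$, the
lower bound is clear. Otherwise, take any $\varepsilon$ with
$\sigma(\theta)<\varepsilon<\eta_0/(3A)$. Apply Theorem \ref{converse} to a
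minimizer $f$ with $|f|_2=1$, and with $\eta=3A\varepsilon$. We obtain
$|f-F|_2\le\frac23$, so $F\ne0$. Thus some $\theta^{(j)}$ lies within
$3A\varepsilon$ of $\theta$, and it satisfies $\lambda_j\le T+3$. Letting
$\varepsilon$ decrease to $\sigma(\theta)$ gives the claim.
\end{proof}

\section{The algorithm}\label{algo}

We take $N=(TXD)^{C_0}$ with $C_0$ an integer, so that polynomial time means
$N^C$ bit operations. Besides Remark \ref{exact}, we use only standard
polynomial time procedures for matrices over $\Q(i)$. These are exact linear
algebra, the computation of the signature of a Hermitian form, and the
approximation of eigenvalues and of Hermitian spectral subspaces across a gap.
We first locate the spectral parameters.

\begin{proposition}\label{search}
One can compute in polynomial time a rational number $T'\in[T,T+1]$ and a set
$\mathcal Z\subset\Q(i)^{n-1}$ of $\prec1$ points, each within $n2^{-N}$ of
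$\Theta$, such that
\[
\lambda_j\le T'\ \Longrightarrow\ \dist(\theta^{(j)},\mathcal Z)\le n2^{-N},
\qquad
\lambda_j>T'\ \Longrightarrow\ \dist(\theta^{(j)},\mathcal Z)>2^{-N/4}.
\]
\end{proposition}

\begin{proof}
Let $A=N^C$ bound both factors implicit in Theorem \ref{twosided}. Choose
$l_0\ll\log N$ with $n2^{-l_0}\le N^{-C_1}$ and $2nA^22^{-l_0}<1$. Cover
$\Theta\subset\R^{2n-2}$ by $\prec1$ dyadic cubes of side $2^{-l_0}$. For
$l=l_0,\dots,N$, we retain a cube of side $2^{-l}$ if it meets $\Theta$ and its
center $\theta$ satisfies $\sigma(\theta)\le2nA2^{-l}$. If $l<N$, we then
subdivide the retained cubes. The first test is semi-algebraic of fixed format,
and the second is the computation of a signature.

By Theorem \ref{twosided}, a cube which contains some $\theta^{(j)}$ with
$\lambda_j\le T+2$ is retained. Also, the center of each retained cube lies
within $2nA^22^{-l}$ of $\Sigma$. By \eqref{known}, only $\prec1$ cubes are
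retained at each stage, so the search takes polynomial time.

Let $\mathcal Z'$ be the set of centers retained at stage $N$. Choose $T'$ at
distance $\succ1$ from all the numbers $\frac{n^3-n}{24}+\re\theta_2$ with
$\theta\in\mathcal Z'$. Let $\mathcal Z$ consist of the centers for which this
number is less than $T'$. The gap about $T'$ is larger than $2^{-N/4}$, and
both implications follow.
\end{proof}

Let $\varphi_1,\dots,\varphi_m$ be the forms with $\lambda_j\le T'$, and let
$Z\subset V$ be the span of $f_1,\dots,f_m$. By \eqref{riesz}, $\dim Z=m$. We
next recover this space. No separation between the $\theta^{(j)}$ is needed.

\begin{proposition}\label{space}
One can compute in polynomial time the number $m$ and polynomials
$z_1,\dots,z_m\in V$ such that
\[
\Big|z_i-\sum_{j=1}^mS_{ji}f_j\Big|_2\prec2^{-N/16}
\]
for some matrix $S$ with $\|S\|,\|S^{-1}\|\prec1$.
\end{proposition}

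\begin{proof}
Let $A_\theta$ be the non-negative operator on $V$ which represents $Q_\theta$.
We compute exactly
\[
R_\theta:=(1+2^NA_\theta)^{-1},\qquad R:=\sum_{\theta\in\mathcal Z}R_\theta.
\]
If $|v|_2=1$, then $|R_\theta v|_2\le1$ and $Q_\theta(R_\theta v)\le2^{-N}$.
Apply Theorem \ref{converse} with $\varepsilon=2^{-N/2}$ and $\eta=2^{-N/4}$. By
Proposition \ref{search}, the resulting $F$ is a combination of
$\varphi_1,\dots,\varphi_m$. Replacing each $\varphi_j$ by $f_j$ and summing
over $\theta$, we find
\begin{equation}\label{range}
\dist(Rv,Z)\prec2^{-N/16}.
\end{equation}

Now let $v\in Z$ be a unit vector. By \eqref{riesz}, there is $j\le m$ with
$|\langle v,f_j\rangle|\succ1$. Choose $\theta\in\mathcal Z$ within $n2^{-N}$
of $\theta^{(j)}$. Since $(x/(1+x))^2\le x$ for $x\ge0$, \eqref{upper} gives
\[
|f_j-R_\theta f_j|_2^2\le2^NQ_\theta(f_j)\prec2^{-N}.
\]
Therefore
\begin{equation}\label{lower}
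\langle Rv,v\rangle\ge\langle R_\theta v,v\rangle\ge|R_\theta v|_2^2\ge
\frac{|\langle v,R_\theta f_j\rangle|^2}{|f_j|_2^2}\succ1.
\end{equation}

By \eqref{range}, \eqref{lower}, and the min-max principle, $R$ has $m$
eigenvalues $\succ1$, and all its other eigenvalues are $\prec2^{-N/16}$. So $m$
is the number of eigenvalues exceeding $2^{-N/32}$. We compute
$z_1,\dots,z_m$ within $2^{-N}$ of an orthonormal basis of the corresponding
spectral subspace. On that subspace $\|R^{-1}\|\prec1$, so \eqref{range} gives
$\dist(z_i,Z)\prec2^{-N/16}$. The projections of the $z_i$ to $Z$ are thus
almost orthonormal, and the bounds for $S$ follow from \eqref{riesz}.
\end{proof}

It remains to read off the eigenvalues, and to decide which of them belong to
the same form.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $m\ge1$. Let $\TT_1,\dots,\TT_q$, with $q\le nX$, be the
operators $\DD_2,\dots,\DD_n$ and $T_{p,k}$, $p\le X$. Write
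$\TT_l\varphi_j=t_{lj}\varphi_j$. For $j\le m$ we have $|t_{lj}|\prec1$. Each
$\TT_l$ acts on $V$ by a computable rational matrix, and
\[
|\TT_lf|_1\prec|f|_2\quad(f\in V),\qquad
|\TT_lf_j-t_{lj}f_j|_1\prec2^{-N}.
\]
Both bounds follow from \eqref{markov}, Proposition \ref{approx}, and the fact
that the Hecke translates of $U_1$ lie in $K_2$.

Let $W_l$ be the matrix which expresses, in the basis $z_1,\dots,z_m$, the
orthogonal projections of the $\TT_lz_i$ onto the span of that basis, taken with
respect to $|\cdot|_1$. By \eqref{riesz} and Proposition \ref{space}, the Gram
matrix of the $z_i$ for $|\cdot|_1$ has an inverse of norm $\prec1$. Hence
\begin{equation}\label{matrices}
\big\|W_l-S^{-1}\diag(t_{l1},\dots,t_{lm})S\big\|\prec2^{-N/16}.
\end{equation}
Put $\varepsilon:=2^{-N/20}$. Then the left hand side is at most $\varepsilon$.
By Gershgorin's theorem applied to $SW_lS^{-1}$, approximating the eigenvalues
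of $W_l$ yields a set $\mathcal A_l\subset\Q(i)$ of at most $m$ points at
Hausdorff distance at most $\varepsilon$ from $\{t_{l1},\dots,t_{lm}\}$.

Let $A=N^C$ be a bound for $\|S\|\,\|S^{-1}\|$. Put $J:=100qA^2$ and
$D':=nD+\lceil C\log N\rceil$. Among the numbers $2^{-D'}J^{-i}$,
$0\le i\le qm^2$, we can find $\rho$ such that no two points of the same
$\mathcal A_l$ have their distance in $(\rho/J,\rho]$. We have $m\le T^C$,
$q\le nX$, and $J\prec1$. So, if $C_0$ is large enough,
\[
\varepsilon\le\rho/J.
\]
Each $\mathcal A_l$ splits into clusters of diameter at most $\rho/J$, at mutual
distances greater than $\rho$. Choose a representative in each cluster. Then
$t_{lj}$ lies within $2\rho/J$ of one representative $b_{lj}$, and at distance
at least $\rho/2$ from the others.

For a tuple $b=(b_1,\dots,b_k)$ of representatives, with $k\le q$, let $m(b)$ be
the number of $j\le m$ with $(b_{1j},\dots,b_{kj})=b$. Stack the matrices
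$W_1-b_1,\dots,W_k-b_k$ into a $km\times m$ matrix. By \eqref{matrices}, its
singular values agree with the numbers
\[
\Big(\sum_{l\le k}|t_{lj}-b_l|^2\Big)^{1/2}\qquad(1\le j\le m),
\]
taken in order, up to a factor $A$ and an additive error $\sqrt q\,\varepsilon$.
Thus $m(b)$ of them are at most $3A\sqrt q\,\rho/J<\rho/(4A)$. The others are
at least $\rho/(2A)-\sqrt q\,\varepsilon>\rho/(4A)$. So $m(b)$ is obtained by
computing a signature.

We extend the tuples one coordinate at a time, and discard those with $m(b)=0$.
At most $m$ tuples survive at each step, so at most $qm^2$ signatures are
needed. We list each surviving tuple of length $q$ exactly $m(b)$ times. The
entries of this list correspond bijectively to $\varphi_1,\dots,\varphi_m$, and
they give all $t_{lj}$ with error at most $2^{-D'}$.

Finally, $\mu^{(j)}$ is the multiset of roots of
$x^n+\sum_{k\ge2}(-1)^k\theta^{(j)}_kx^{n-k}$. The error in these roots is
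$\prec2^{-D'/n}$, which is less than $2^{-D-1}$ by the choice of $D'$. Every
step takes $N^C$ bit operations.
\end{proof}

\begin{proof}[Proof of Corollary \ref{numbers}]
Fix $T$ and $X$ so that the number in question is among those computed in
Theorem \ref{main}. The forms with $\lambda_j\le T+1$ give rise to finitely many
such numbers. Hence a fixed rational approximation distinguishes the given one
from all different ones. For large $D$, we run the algorithm and return the
output closest to this approximation.
\end{proof}

\end{document}
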